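# The monochromatic cycle partition number is Θ(r log r), even for mean colourings

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the order of magnitude of the number of monochromatic cycles needed to partition an $r$-edge-coloured complete graph, a problem going back to Erdős, Gyárfás and Pyber. We construct colourings that require $\Omega(r\log r)$ monochromatic paths, improving the bound $(1-o(1))r\log\log r$ of Li and Wang. We also prove that $O(r\log r)$ cycles suffice for complete graphs and balanced complete bipartite graphs of every order, assuming only that the *average* number of colours at a vertex is at most $r$. This answers a question of Conlon and Stein, for which no finite bound was known when $r\ge4$.

## 1. Introduction

As usual, single vertices and single edges count as cycles. A partition of a graph means a partition of its vertex set. Logarithms are natural unless a base is shown.

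In an edge-coloured graph, let $c(v)$ be the number of colours on the edges at $v$. For any function $\mu$ on the vertices, write $\mu(S)=\sum_{v\in S}\mu(v)$. The colouring is *$r$-local* if $c(v)\le r$ for all $v$, and *$r$-mean* if $c(V)\le r|V|$. Every $r$-colouring is $r$-local, and every $r$-local colouring is $r$-mean.

### Previous results

**Complete graphs.** Erdős, Gyárfás and Pyber [5] proved that every $r$-coloured $K_n$ can be partitioned into $O(r^2\log r)$ monochromatic cycles, and conjectured that $r$ cycles suffice. Gyárfás, Ruszinkó, Sárközy and Szemerédi [7] obtained the bound $100r\log r$ for $n\ge n_0(r)$. Pokrovskiy [14] showed that $r+1$ cycles can be necessary. The best lower bound, for both paths and cycles, is $(1-o(1))r\log\log r$, proved recently by Li and Wang [11].

**Local colourings.** Conlon and Stein [4] proved the bound $O(r^2\log r)$. For $n\ge n_0(r)$, this was improved to $2r^2$ by Lang and Stein [10] and to $O(r\log r)$ by Sárközy [15].

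**Mean colourings.** Conlon and Stein [4] asked whether the number of cycles can be bounded by any function of $r$, and proved this for $r=2$. Biró, Lang, Martin, Mota, Pokrovskiy, Ruszinkó and Sárközy [1] recently settled $r=3$.

**Bipartite graphs.** For $r$-colourings of $K_{n,n}$, Haxell [8] proved the bound $O((r\log r)^2)$, and Peng, Rödl and Ruciński [13] proved $O(r^2\log r)$. Lang and Stein [10] obtained $4r^2$ for $n\ge n_0(r)$. Li and Wang [11] gave a lower bound of $\Omega(r\log r)$.

### New results

**Theorem 1.** For every sufficiently large $r$ and every $n\ge n_0(r)$, there is an $r$-colouring of $K_n$ in which every family of at most $\frac1{500}r\log r$ vertex-disjoint monochromatic paths leaves at least $n/\sqrt r$ vertices uncovered.

**Theorem 2.** There is an absolute constant $C$ such that, for all integers $r\ge2$ and $n\ge1$, every $r$-mean coloured $K_n$ and every $r$-mean coloured $K_{n,n}$ can be partitioned into at most $Cr\log r$ monochromatic cycles.

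Every cycle has a spanning path, and $K_{n,n}$ is a spanning subgraph of $K_{2n}$. So the two theorems close all the gaps above, up to constant factors.

**Corollary 3.** The number of monochromatic cycles needed, in the worst case, to partition an $r$-coloured complete graph is $\Theta(r\log r)$. The same holds for paths, for $r$-local and $r$-mean colourings, and for balanced complete bipartite graphs.

### Methods

The starting point for Theorem 2 is the idea behind Yuster's work on mean Ramsey–Turán numbers [16]. There the mean condition is treated as a budget of vertex–colour incidences. This budget forces dense colours to exist, and it permits a reduction to an auxiliary graph with boundedly many colours. A related count for local colourings appears in [4].

Yuster's count is used directly in Lemma 6, and a weighted count gives Lemma 5. His reduction discards the rare colours. We cannot do that, because every vertex must be covered and some vertices may see only rare colours. Instead, in Lemma 4, the incidence budget pays for connections between pairs of vertices. Dependent random choice (see [6]) then reduces the problem to auxiliary graphs with just three colours. The overall scheme of absorbing structure, greedy cycles and one-sided covering is that of [5].

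The construction for Theorem 1 shares a feature with that of Li and Wang [11]: the vertices lie in ordered classes and carry random injective labels indexed by the earlier classes. In our construction the colour of an edge is determined in two rounds. The later endpoint supplies a label, and the earlier endpoint responds to that label. As a result, neither side of the monochromatic components can be covered efficiently.

## 2. Proof of Theorem 1

Let $q$ be a large power of $2$. Let $\Gamma$ be a vector space over $\mathbb F_2$ with $8q$ elements, and let $P_1,\dots,P_q$ be distinct linear hyperplanes of $\Gamma$. Then $|P_k\setminus P_l|=2q$ for $k\ne l$.

### The vertices

A random *profile* $(l,z,f,g)$ is generated as follows.

1. Choose a *type* $l\in[q]$ and an element $z\in\mathbb Z_{q^2}$, uniformly and independently.
2. For $k=1,\dots,l-1$ in turn, choose $f(k)=(a_k,b_k)$ uniformly from
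$$\bigl(P_k\setminus(P_l\cup\{a_1,\dots,a_{k-1}\})\bigr)\times[q].$$
3. For each $(a,b)\in P_l\times[q]$ in a fixed order, choose $g(a,b)$ uniformly among the elements of $[2q]$ not already chosen as $g(a,b')$ for some $b'$.

Whatever the earlier choices were, each choice in step 2 has at least $q^2$ options, and each choice in step 3 has at least $q$ options.

There are finitely many profiles. So for all large $n$ we can assign profiles $(l_v,z_v,f_v,g_v)$ to the vertices $v$ of $K_n$ in such a way that every set $E$ of profiles satisfies
$$\tfrac12 n\Pr(E)\ \le\ \#\{v:\text{the profile of }v\text{ is in }E\}\ \le\ 2n\Pr(E).\tag{1}$$

### The colouring

If $u$ and $v$ have the same type, give $uv$ the *inner* colour $z_u+z_v\in\mathbb Z_{q^2}$.

If $u$ has type $k$ and $v$ has a larger type, let $(a,b)=f_v(k)$. Give $uv$ the *cross* colour $(a,g_u(a,b))\in\Gamma\times[2q]$. This is defined because $a\in P_k$.

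In total we use at most $17q^2$ colours.

For $k\in[q]$, $(a,b)\in P_k\times[q]$ and $i\in[2q]$, the *block* $(k,a,b,i)$ is the complete bipartite graph with left and right sides
$$\{u:l_u=k,\ g_u(a,b)=i\}\qquad\text{and}\qquad\{v:l_v>k,\ f_v(k)=(a,b)\}.$$
We say that this block has type $k$ and colour $(a,i)$, and that it belongs to the *bundle* $(k,a,b)$. All blocks in a bundle have the same right side. Every edge of a cross colour lies in a block of that colour.

*Blocks of the same colour are vertex-disjoint.* To see this, consider a vertex $v$ of type $l$.

- The blocks with $v$ on the left have colours $(a,g_v(a,b))$, where $(a,b)\in P_l\times[q]$. These are distinct by step 3.
- The blocks with $v$ on the right have colours $(a_k,i)$, where $k<l$ and $i\in[2q]$. These are distinct by step 2.
- The two lists are disjoint, because $a_k\notin P_l$.

Hence a path in a cross colour lies in a single block and alternates between its sides.

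### Few paths miss many vertices

Put $\lambda=\frac15\log_2q$, and fix a family of at most $\lambda q^2$ disjoint monochromatic paths. Call a block *used* if it contains an edge of one of the paths. At most $\lambda q^2$ blocks are used.

Let $t_\beta$ be the number of used blocks in the bundle $\beta$. Let $s_k$ be the number of bundles $\beta$ of type $k$ with $t_\beta>0$. Call a bundle $\beta$ *heavy* if $t_\beta>q/2$, and a type $k$ *heavy* if $s_k>q^2/2$. There are at most $2\lambda q$ heavy bundles and at most $2\lambda$ heavy types. Call a used block *light* if neither its bundle nor its type is heavy.

We first count the vertices on paths that do not lie in light blocks. A path in a block, with $m\ge1$ vertices on a given side, has at most $2m+1\le3m$ vertices. Using (1) and the disjointness of the paths, we obtain three bounds.

- Each type has at most $2n/q$ vertices. Counting left sides, the paths in blocks of heavy types cover at most $3\cdot2\lambda\cdot2n/q=12\lambda n/q$ vertices.
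- The right side of a bundle has at most $2n/q^2$ vertices. So the paths in heavy bundles cover at most $3\cdot2\lambda q\cdot2n/q^2=12\lambda n/q$ vertices.
- A single vertex, or a path in an inner colour, involves one type and at most two values of $z$. It therefore has at most $4n/q^3$ vertices. Such paths cover at most $4\lambda n/q$ vertices.

The total is at most $28\lambda n/q$.

Next, let $E$ be the set of profiles $(l,z,f,g)$ such that

(a) for every non-heavy type $k<l$, the bundle $(k,f(k))$ contains no used block;

(b) for every non-heavy bundle $(l,a,b)$, the block $(l,a,b,g(a,b))$ is not used.

A vertex whose profile is in $E$ lies in no light block.

Condition on the type $l$, and recall that $1-x\ge4^{-x}$ for $0\le x\le\frac12$. For a non-heavy type $k<l$, given any earlier choices, the choice of $f(k)$ satisfies (a) with probability at least $1-s_k/q^2\ge4^{-s_k/q^2}$. Likewise, for a non-heavy bundle $\beta=(l,a,b)$, the choice of $g(a,b)$ satisfies (b) with probability at least $4^{-t_\beta/q}$.

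Let $M_l$ be the number of used blocks of type $l$. Both $\sum_ks_k$ and $\sum_lM_l$ are at most $\lambda q^2$. Multiplying the conditional probabilities and using convexity gives
$$\Pr(E)\ \ge\ 4^{-\lambda}\cdot\frac1q\sum_{l=1}^q4^{-M_l/q}\ \ge\ 16^{-\lambda}=q^{-4/5}.$$
By (1), for large $q$ the number of uncovered vertices is at least
$$\left(\tfrac12q^{-4/5}-\frac{28\lambda}q\right)n\ \ge\ \tfrac14q^{-4/5}n.$$

Given a large $r$, let $q$ be the largest power of $2$ with $17q^2\le r$. Then $q^2>r/68$, so
$$\lambda q^2\ge\frac{r\log(r/68)}{680\log2}\ge\frac{r\log r}{500}\qquad\text{and}\qquad\tfrac14q^{-4/5}\ge\tfrac14r^{-2/5}\ge r^{-1/2}.$$
This proves Theorem 1. ∎

## 3. Tools for the upper bound

We use four published results.

**Theorem A** (Korándi, Lang, Letzter and Pokrovskiy [9]). There is an absolute integer $L$ with the following property. Every $3$-edge-coloured graph on $k$ vertices, in which each vertex is non-adjacent to at most $k/4$ other vertices, can be partitioned into at most $L$ monochromatic paths.

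This is a special case of the main theorem of [9], which partitions every sufficiently large $t$-coloured graph on $k$ vertices with minimum degree at least $k/2+1200t\log k$ into $O(t^2)$ monochromatic cycles. Graphs of bounded order can be partitioned into single vertices.

**Theorem B** (Bondy and Fan [2]). If a $2$-connected graph on $k\ge3$ vertices has non-negative edge weights with total $W$, then it contains a cycle of length at least $3$ and weight at least $2W/(k-1)$.

**Theorem C** (Conlon, Fox and Sudakov [3, Theorem 4.7], in a weaker form). Let $H$ be a bipartite graph with $h$ vertices and maximum degree at most $\Delta$. Every bipartite graph with edge density at least $\varepsilon$ and with $N\ge32\varepsilon^{-\Delta}h$ vertices on each side contains $H$.

**Theorem D** (Montgomery [12]). There are absolute positive integers $\Delta_0$ and $m_0$ with the following property. For every $m\ge m_0$ there is a bipartite graph of maximum degree at most $\Delta_0$, with sides $X$ and $Y\sqcup Z$, where $|X|=3m$ and $|Y|=|Z|=2m$, which has a perfect matching after any $m$ vertices of $Z$ are deleted.

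## 4. Covering a set with few colour incidences

The following lemma is the main step. The vertices of $B$ may see arbitrarily many colours, and these numbers may vary widely from vertex to vertex.

**Lemma 4.** Let $\kappa=29L^2$, and let $s$ be a positive integer. Suppose that the complete bipartite graph between non-empty sets $A$ and $B$ is edge-coloured so that
$$c(x)\le s\ \text{ for all }x\in A,\qquad c(B)\le\frac{|A|}{\kappa s^6}.$$
Then $B$ can be covered by at most $4s$ disjoint monochromatic cycles, which together use between $|B|-s$ and $|B|$ vertices of $A$.

**Proof.** For $u\in B$ put $\rho(u)=\sqrt{c(u)/|A|}$, and let
$$\sigma=\sum_{u\in B}\rho(u)^2\le\frac1{\kappa s^6}.$$

**Links.** For distinct $u,v\in B$ and a colour $i$, let $N_i(u,v)$ be the set of $x\in A$ such that $xu$ and $xv$ both have colour $i$. If this set is non-empty, call $(uv,i)$ a *link* of colour $i$ and *cost* $1/|N_i(u,v)|$.

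Any list of links of total cost at most $1$, with repetitions allowed, has distinct representatives in the corresponding sets $N_i(u,v)$. Indeed, sort the sets by increasing size. The $j$th set then has at least $j$ elements, so representatives can be chosen greedily.

It therefore suffices to partition $B$ into at most $4s$ cyclic sequences such that

- at most $s$ sequences are single vertices, and these need no links;
- in each other sequence, consecutive vertices are joined by links of one colour;
- the total cost of all these links is at most $1$.

A cyclic sequence of length two uses its link twice. Inserting the representatives between consecutive vertices then gives the required cycles.

**Choosing three vertices of $A$.** For $x\in A$, define $\ell_x(uv)=1/|N_i(u,v)|$ if $xu$ and $xv$ have the same colour $i$, and $\ell_x(uv)=0$ otherwise. Each colour $i$ with $N_i(u,v)\neq\emptyset$ contributes exactly $1$ to $\sum_x\ell_x(uv)$. Hence, for uniformly random $x\in A$,
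$$\mathbb E\,\ell_x(uv)\le\frac{\min\{c(u),c(v)\}}{|A|}\le\rho(u)\rho(v).\tag{2}$$

Choose $x_1,x_2,x_3\in A$ uniformly and independently. Write $\ell_j=\ell_{x_j}$ and $\ell=\min\{\ell_1,\ell_2,\ell_3\}$. Put $p=\rho(u)\rho(v)$. By Markov's inequality and independence, $\Pr(\ell(uv)>t)\le(p/t)^3$. Thus
$$\mathbb E\,\ell(uv)^2\le p^2+\int_p^\infty2t\,(p/t)^3\,dt=3p^2.\tag{3}$$

Summing over unordered pairs in $B$, we have $\sum_{uv}\rho(u)^2\rho(v)^2\le\sigma^2/2$. By (2) and (3), we can therefore fix $x_1,x_2,x_3$ so that
$$\sum_{uv}\ell(uv)^2+\sum_{j=1}^3\sum_{uv}\rho(u)\rho(v)\,\ell_j(uv)\le3\sigma^2.\tag{4}$$

A *class* is a non-empty set $B_{j,i}=\{u\in B:x_ju\text{ has colour }i\}$, regarded as carrying its index $(j,i)$. There are at most $3s$ classes. Any two vertices $u,v\in B_{j,i}$ are joined by a link of colour $i$ and cost $\ell_j(uv)$.

For each $j$, the classes $B_{j,i}$ partition $B$. The common refinement of these three partitions has at most $s^3$ parts, which we call *cells*.

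**Step 1: cheap paths in each cell.** Let $Q$ be a cell with $k$ vertices. For $u\in Q$, define $y(u)\ge0$ by
$$y(u)^2=\frac4k\sum_{v\in Q\setminus\{u\}}\ell(uv)^2.$$
At most $k/4$ vertices $v\in Q\setminus\{u\}$ satisfy $\ell(uv)>y(u)$. By (4) we have $\sum_{u\in Q}y(u)^2\le24\sigma^2/k$, so Cauchy–Schwarz gives $y(Q)\le5\sigma$.

Form an auxiliary graph on $Q$ by joining $u$ and $v$ when $\ell(uv)\le y(u)+y(v)$. Colour this edge with an index $j\in\{1,2,3\}$ for which $\ell_j(uv)=\ell(uv)$. By Theorem A, the auxiliary graph can be partitioned into at most $L$ monochromatic paths.

Assign each path of auxiliary colour $j$ to the class $B_{j,i}$ containing $Q$, taking $j=1$ for one-vertex paths. Consecutive vertices $u,v$ of the path are then joined by a link of colour $i$ and cost $\ell(uv)$. These links have total cost at most $2y(Q)\le10\sigma$.

Doing this in every cell partitions $B$ into at most $M:=Ls^3$ paths of links. Each path is assigned to a class, and the total cost is at most $10s^3\sigma$.

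**Step 2: joining the paths assigned to a class.** Put $\tau=\sqrt\sigma$, so that $\rho(u)\le\tau$ for all $u\in B$. Discard every path $P$ with $\rho(V(P))<4\tau$.

For each remaining path, let its *head* be the shortest initial segment of $\rho$-weight at least $\tau$. Define its *tail* in the same way from the other end. Both have weight less than $2\tau$. They are disjoint, since otherwise they would cover the whole path.

For each class $B_{j,i}$ to which at least one remaining path is assigned, order these paths cyclically. Let $T$ be the tail of one path and $S$ the head of the next, which is the same path if there is only one. The sets $T$ and $S$ are disjoint, and $\rho(T)\rho(S)\ge\sigma$. By (4), there are $u\in T$ and $v\in S$ with
$$\ell_j(uv)\le3\sigma.$$
Discard the vertices of $T$ after $u$ and the vertices of $S$ before $v$, and add the link $(uv,i)$.

Doing this at every junction turns the remaining paths assigned to $B_{j,i}$ into one cyclic sequence. It has at least two vertices, and all its links have colour $i$.

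We obtain at most $3s$ cyclic sequences, and the new links cost at most $3M\sigma$ in total. Each path lost weight at most $4\tau$. So the set $R$ of all discarded vertices satisfies $\rho(R)\le4M\tau$.

**Step 3: the discarded vertices.** By (2), there is $x_4\in A$ with
$$\sum_{\{u,v\}\subseteq R}\ell_{x_4}(uv)\le\tfrac12\rho(R)^2\le8M^2\sigma.$$
Split $R$ into at most $s$ sets according to the colour of the edge to $x_4$. Order each set cyclically in any way, using links of that colour. Each pair is used at most twice, so these links cost at most $16M^2\sigma$.

We have partitioned $B$ into at most $4s$ cyclic sequences, and only those from Step 3 can be single vertices. The total cost is at most
$$(10s^3+3M+16M^2)\sigma\le29L^2s^6\sigma\le1.\qquad∎$$

## 5. Heavy cycles and an absorbing structure

**Lemma 5.** Let $G$ be an edge-coloured graph with at least one edge, and let $\mu$ be a non-negative function on $V(G)$. Then $G$ contains a monochromatic cycle $F$ on at least two vertices with
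$$\mu(V(F))\ \ge\ \theta:=\frac{\sum_v\mu(v)\deg_G(v)}{c(V(G))}.$$

**Proof.** Give each edge $uv$ the weight $\mu(u)+\mu(v)$. The total edge weight is $\theta\,c(V(G))$.

Decompose the graph of each colour into its bridges and its maximal $2$-connected subgraphs, and call these subgraphs *pieces*. For one colour, the sum of $|V(J)|-1$ over its pieces $J$ is at most the number of vertices incident with that colour. The sum over the pieces of all colours is therefore at most $c(V(G))$. So some piece $J$ has edge weight at least $\theta(|V(J)|-1)$.

If $J$ is an edge, take $F=J$. Otherwise Theorem B gives a cycle $F$ in $J$ whose edge weight, which equals $2\mu(V(F))$, is at least $2\theta$. ∎

Call a vertex set in a bipartite graph *balanced* if it has equally many vertices on the two sides.

**Lemma 6.** There is an absolute positive integer $D$ with the following property. Let $s\ge2$ and $N\ge s^D$. Every $s$-locally coloured $K_{N,N}$, with sides $V_1$ and $V_2$, has a balanced set $U$ and subsets $A_j\subseteq U\cap V_j$ $(j=1,2)$ such that

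1. $|U\cap V_j|\le N/4$ and $|A_1|=|A_2|\ge N/s^D$;
2. whenever $S_j\subseteq A_j$ and $|S_1|=|S_2|$, the set $U\setminus(S_1\cup S_2)$ is spanned by a monochromatic cycle.

**Proof.** We build a bounded-degree graph with the second property, and then embed it in one colour.

Let $m\ge m_0$. Take two disjoint copies of the graph in Theorem D, on $X,Y,Z$ and on $X',Y',Z'$. Split $Z=A_1\sqcup Z_0$ and $Z'=A_2\sqcup Z_0'$ into sets of size $m$, and add a perfect matching between $Z_0$ and $Z_0'$. The resulting graph $T$ is bipartite. Its sides are $P=Y\cup Z\cup X'$ and $Q=X\cup Y'\cup Z'$, each of size $7m$.

If $S_j\subseteq A_j$ and $|S_1|=|S_2|=k$, then $T-S_1-S_2$ has a perfect matching. To find one, take $m-k$ of the added edges. Exactly $m$ vertices then remain in each of $Z$ and $Z'$, and Theorem D completes the matching.

Write $Q=\{q_1,\dots,q_{7m}\}$. Obtain $H$ from $T$ by adding

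- a cycle $u_1v_1u_2v_2\cdots u_{7m}v_{7m}$ on new vertices;
- the edge $q_iv_i$ for each $i$;
- the edge $u_ip$ for each edge $pq_i$ of $T$.

The graph $H$ is connected and bipartite. Its sides are $P\cup\{v_1,\dots,v_{7m}\}$ and $Q\cup\{u_1,\dots,u_{7m}\}$, each of size $14m$. Its maximum degree is at most $\Delta:=2\Delta_0+3$.

For each edge $pq_i$ of a perfect matching of $T-S_1-S_2$, replace the edge $u_iv_i$ of the new cycle by the path $u_i\,p\,q_i\,v_i$. This gives a Hamilton cycle of $H-S_1-S_2$.

Now let $e_i$ be the number of edges of colour $i$ in $K_{N,N}$. Colour $i$ is incident with at least $2\sqrt{e_i}$ vertices. Counting incidences as in [16] gives $\sum_i\sqrt{e_i}\le sN$, and hence
$$N^2=\sum_ie_i\le sN\max_i\sqrt{e_i}.$$
So some colour has density at least $s^{-2}$.

Take $m=\lfloor N/(896s^{2\Delta})\rfloor$. If $D$ is a large enough absolute constant, then $m\ge m_0$ and $m\ge N/s^D$. Since $H$ has $28m$ vertices, Theorem C gives a monochromatic copy of $H$. Let $U$ be its vertex set. As $H$ is connected, its two sides lie on opposite sides of $K_{N,N}$. After exchanging the names of $A_1$ and $A_2$ if necessary, both properties hold. ∎

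## 6. Proof of Theorem 2

It suffices to treat $K_{n,n}$. Indeed, if a complete graph has odd order, remove a vertex with the largest value of $c(v)$ and use it as a cycle. What remains is still $r$-mean coloured, and so is any spanning balanced complete bipartite subgraph of it.

So consider an $r$-mean colouring of $K_{n,n}$ with sides $V_1,V_2$. Throughout, $c$ refers to this colouring. Passing to a subgraph can only reduce the number of colours at a vertex. Put
$$s=16r,\qquad\delta=\frac1{8\kappa s^{D+7}},\qquad t=\lceil s\log(1/\delta)\rceil=O(r\log r).$$
Call a vertex *high* if $c(v)>s$, and *low* otherwise. Since $c(V_1\cup V_2)\le2rn$, fewer than $n/8$ vertices are high.

If $n\ge2s^D$, apply Lemma 6 to $\lceil n/2\rceil$ low vertices from each side. This gives sets $U,A_1,A_2$ with $|U\cap V_j|\le n/4$ and $|A_1|=|A_2|\ge n/(2s^D)$. If $n<2s^D$, put $U=\emptyset$.

We now remove monochromatic cycles outside $U$. At each stage, let $X$ be the set of uncovered high vertices, and let $W$ be the set of uncovered low vertices outside $U$. Every cycle removed in Phases 1 and 2 has at least two vertices and is therefore balanced. Hence $X\cup W$ stays balanced.

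**Phase 1: high vertices.** In this phase we use only edges between $X$ and $W$. Each cycle contains equally many high and low vertices, so the whole phase uses fewer than $n/8$ low vertices. Thus $W$ always has at least $n-n/8-n/4-n/8=n/2$ vertices on each side.

While $X\ne\emptyset$, apply Lemma 5 to the graph of edges between $X$ and $W$, with $\mu=c$ on $X$ and $\mu=0$ on $W$. It gives a monochromatic cycle of weight at least
$$\frac{c(X)\cdot n/2}{2rn}\ge\frac{c(X)}s.$$
Remove this cycle and repeat. After at most $t$ cycles,
$$c(X)\le2rn\,e^{-t/s}\le s\delta n.\tag{5}$$

**Phase 2: low vertices.** Write $W_j=W\cap V_j$, and assume by symmetry that $|W_1|\le|W_2|$. Removing balanced cycles preserves this inequality.

While $W_1\neq\emptyset$, apply Lemma 5 to the graph between $W_1$ and $W_2$, with $\mu$ the indicator function of $W_1$. It gives a monochromatic cycle containing at least
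$$\frac{|W_1||W_2|}{2s|W_2|}=\frac{|W_1|}{2s}$$
vertices of $W_1$. After removing at most $2t$ such cycles, we have $|W_1|\le\delta n$.

Let $B=X\cup W$ be the set now left uncovered outside $U$. Since $B$ is balanced, $|W_2|\le|W_1|+|X|$. Also $s|X|\le c(X)$. So (5) gives
$$c(B)\le c(X)+s\bigl(2\delta n+|X|\bigr)\le4s\delta n=\frac n{2\kappa s^{D+6}}.\tag{6}$$
If $n<2s^D$, then $c(B)<1$. In that case both $B$ and $U$ are empty, and we are done.

**Phase 3: the remaining vertices.** Suppose that $n\ge2s^D$. If $B$ is empty, we finish with one cycle spanning $U$. Otherwise put $B_j=B\cap V_j$, so that $|B_1|=|B_2|\ge1$.

By (6), $c(B)\le|A_j|/(\kappa s^6)$, and all vertices of $A_j$ are low. So Lemma 4 applies to each of the two disjoint pairs $(A_2,B_1)$ and $(A_1,B_2)$. It covers $B$ by at most $8s$ disjoint monochromatic cycles.

Let $S_j\subseteq A_j$ be the set of vertices of $A_j$ used by these cycles. Both $|S_1|$ and $|S_2|$ lie between $|B_1|-s$ and $|B_1|$. Since $|A_1|=|A_2|$, we can make the sizes equal by adding at most $s$ vertices of the corresponding $A_j$ to the smaller set. We use each added vertex as a one-vertex cycle. By Lemma 6, one more monochromatic cycle spans $U\setminus(S_1\cup S_2)$.

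We have partitioned $K_{n,n}$ into at most $3t+9s+1=O(r\log r)$ monochromatic cycles. ∎
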